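\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\e{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The moduli space of hypersurfaces with defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\it Classification codes:} 14J70, 14F20, 14G15 (primary), 14C25, 14B05, 11T23 (secondary).

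\begin{abstract}
A hypersurface in $\P^n$ has defect if one of its Betti numbers above the middle degree differs from that of $\P^{n-1}$. Consider the hypersurfaces of degree $d$ with defect in cohomological degree at least $i$, in any characteristic and with arbitrary singularities. We prove that for large $d$, those containing a linear space of dimension $\lceil i/2\rceil$ form the unique largest component. This follows from a Lefschetz theorem for an arbitrary $n$-dimensional quasiprojective variety, whose exceptional set can have codimension of order $d^n$. We also find the exact codimension of the non-factorial complex hypersurfaces of large degree, and confirm Lindner's prediction that defect has density zero over a finite field. The proof is a moment computation for exponential sums, carried out in cohomology.
\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p\geq 0$, a prime $\ell\neq p$, and integers $n\geq 2$ and $n\leq i\leq 2n-2$. In degrees $j\geq n$, a smooth hypersurface in $\P^n$ has the same Betti numbers as $\P^{n-1}$. A singular one may not, and it is then said to have \emph{defect}. Inside $k[x_0,\dots,x_n]_d$, let $D^i$ be the closure of
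\[\{F\neq 0\mid \dim H^j(V(F),\Q_\ell)\neq\dim H^j(\P^{n-1},\Q_\ell)\ \text{for some}\ j\geq i\}.\]
This locus controls point counts. If $F\notin D^i$ is nonzero and defined over $\FF_q$, the trace formula and Deligne's bound on weights \cite{De} give
\[\#V(F)(\FF_q)=\#\P^{n-1}(\FF_q)+O_{n,d}(q^{(i-1)/2}),\]
which for $i=n$ is the error term of a smooth hypersurface.

The usual way to bound $D^i$ goes through the singular locus. Defect in degree $i$ forces $\dim V(F)_{\rm sing}\geq i-n$ (see Katz's appendix to \cite{Ho}). Slavov \cite{S} determined, for large $d$, the largest family of hypersurfaces whose singular locus has a given positive dimension; see \cite{T} for smaller $d$. In this way one gets a lower bound of order $d^{\,i-n}$ for $\codim D^i$. We show that the true order is $d^{\lceil i/2\rceil}$.

Put $b=\lceil i/2\rceil$. Let $Z^1$ be the set of forms that vanish on some $b$-dimensional linear space, and let $Z^2$ be the closure of the set of forms that vanish on some integral $b$-dimensional quadric.

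\begin{theorem}\label{thm:defect}
Suppose that $d\geq(6n+2)^{b+2}$. Then $Z^1$ is the unique irreducible component of $D^i$ of maximal dimension, and
\[\codim D^i=a_{n,b}(d):=\binom{d+b}{b}-(b+1)(n-b).\]
If $i$ is even, then $Z^2$ is the unique component of second largest dimension.
\end{theorem}

Our method needs $d$ to be large compared with $n$, and we do not know the answer for small $d$.

Theorem \ref{thm:defect} comes from a statement about an arbitrary variety. Let $W\subset\P^N$ be locally closed of dimension $n\geq 1$; it may be singular or reducible. Put
\[V=k[x_0,\dots,x_N]_d,\qquad e=\left\lfloor\frac{d}{6n+2}\right\rfloor-1,\]
and assume that $e\geq 1$. For $F\in V$, write $X_F=W\cap V(F)$. A \emph{flat} is a subset of $W$ cut out by forms of degree $e$, and its \emph{rank} is the number of conditions that it imposes on such forms. We write $H_j$ for \'etale Borel--Moore homology.

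\begin{theorem}\label{thm:lef}
For each integer $h\geq 0$, there is a closed subset $E_h\subset V$ of codimension greater than $h$ with the following property. For every $F\notin E_h$, there is a flat $Y$ of rank at most $h$ such that the Gysin map
\[H_{j+2}(W-Y)\longrightarrow H_j(X_F-Y),\]
with coefficients in $\FF_\ell$, $\Z_\ell$ or $\Q_\ell$, is bijective for $j\geq n$ and injective for $j=n-1$. More generally, this holds for $H_{j+2}(Y'-Y)\to H_j(X_F\cap (Y'-Y))$ whenever $Y'$ is a flat containing $Y$.
\end{theorem}

For $h=0$ we have $Y=\emptyset$, and this is the Lefschetz theorem for a general hypersurface section. The set $Y$ has dimension less than $n$ as long as $h<\binom{e+n}{n}$, a number of order $d^n$. For $h$ of order $d^{b+1}$, the theorem determines the homology in degrees $\geq 2b$ completely.

\begin{theorem}\label{thm:cycles}
Let $W$ be projective, and let $b$ be an integer with $n/2\leq b\leq n-1$. There is a closed subset $E\subset V$ of codimension at least $\frac12\binom{e+b+1}{b+1}$ such that for $F\notin E$, the section $X_F$ contains only finitely many integral $b$-dimensional closed subvarieties $C_1,\dots,C_s$ of degree at most $d/(14n^2)$, and the natural maps
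\begin{align*}
H_{2b+2}(W,\Z_\ell)\oplus\bigoplus_{a=1}^s\Z_\ell[C_a]&\longrightarrow H_{2b}(X_F,\Z_\ell),\\
H_{j+2}(W,\Z_\ell)&\longrightarrow H_j(X_F,\Z_\ell)\qquad(j>2b)
\end{align*}
are isomorphisms.
\end{theorem}

Thus the new classes in degree $2b$ are algebraic. The order $d^{b+1}$ cannot be improved, since a hypersurface containing a $(b+1)$-plane contains infinitely many $b$-planes.

We give two applications. Call $F$ \emph{factorial} if $k[x_0,\dots,x_n]/(F)$ is a unique factorization domain. For $n\geq 7$, Pukhlikov \cite{Pu} bounded the codimension of the non-factorial forms from below by a quantity of order $d^{n-4}$; his estimates also cover small $d$.

\begin{corollary}\label{cor:fact}
Let $k=\C$, $n\geq 4$ and $d\geq(6n+2)^n$. The closure of the set of non-factorial forms has codimension $\binom{d+n-2}{n-2}-2(n-1)$. Its unique largest component consists of the forms vanishing on a linear space of codimension $2$.
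\end{corollary}

Lindner \cite{Li} proved that in characteristic $0$, defect forces the total Tjurina number to grow at least linearly in $d$. He conjectured that defect requires many singularities in characteristic $p$ as well, and predicted that it has density zero over a finite field.

\begin{corollary}\label{cor:dens}
Let $n\geq 2$ and $b=\lceil n/2\rceil$.
\begin{itemize}
\item[a)] In any characteristic, a hypersurface in $\P^n$ of degree $d\geq(6n+2)^{b+2}$ with isolated singularities and with defect has total Tjurina number at least $a_{n,b}(d)/\binom{n+3}{2}$.
\item[b)] For a fixed finite field $\FF_q$, the proportion of $F\in\FF_q[x_0,\dots,x_n]_d$ such that $V(F)$ has defect tends to $0$ as $d\to\infty$.
\end{itemize}
\end{corollary}

The closest earlier results are the following. In top degree, defect means reducibility, and Benoist \cite{Be} found the optimal codimension in Bertini's irreducibility theorem. In lower degrees, Skorobogatov \cite{Sk} and Raskin--Smith \cite{RS} bound the exceptional locus for hyperplane sections; applied to a Veronese embedding, these bounds do not grow with $d$. Kloosterman \cite{Kl} studied the largest families of \emph{nodal} complex hypersurfaces with defect. Theorem \ref{thm:cycles} is a counterpart, for singular hypersurfaces, of Otwinowska's theorem \cite{O} on Hodge loci of small codimension.

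Here is the idea of the proof of Theorem \ref{thm:lef}. As in \cite{S}, we reduce to positive characteristic. Over $\FF_q$, the quantity $q\cdot\#X_F(\FF_q)-\#W(\FF_q)$ is an exponential sum, and we want to know how rarely it is larger than $q^{(n+1)/2}$. Poonen and Slavov \cite{PS} use the second moment for this purpose, and Xu \cite{Xu} uses higher moments to stratify multiplicative character sums. We take a power $m$ proportional to the rank of $Y$, which gives a sum over $m$-tuples of points of $W$.

The main step is to sort the entries of each tuple greedily into $3n+2$ bins, each imposing independent conditions in degree $e$. The points that fit into no bin are rejected. On the accepted points we have square-root cancellation for most $F$, by the Fourier transform argument of Katz and Laumon \cite{KL}. The rejected points range freely over flats that depend only on the last bin. Since that bin is small, we can afford to fix it, and the sum then factors. So a large sum must either come from a smaller flat or cost a large codimension. We run this argument with cohomological degrees in place of absolute values.

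\section{Notation}

Varieties are reduced, but need not be irreducible. Tate twists are omitted. The codimension of a set of forms is taken in $V$, and the empty set has infinite codimension. We keep the notation $W,n,V,e,X_F$ of the introduction and put $\kappa=6n+2$, so that
\[\kappa(e+1)\leq d<\kappa(e+2).\]

For any subset $B\subset W$, let $\rk B$ be the codimension, among forms of degree $e$, of those vanishing on $B$, and let $\langle B\rangle\subset W$ be their common zero set. Thus $\langle B\rangle$ is the smallest flat containing $B$, and it has the same rank as $B$. Adding a point outside $\langle B\rangle$ raises the rank by one. A finite set $B$ is \emph{independent} if $\rk B=\#B$. Both $\emptyset$ and $W$ are flats.

For a closed subset $C\subset\P^N$, we write $h_C$ for the Hilbert function of its reduced homogeneous coordinate ring.

\section{The Gysin map and the Fourier transform}

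In this section we attach to $F$ and to a subvariety $T\subset W^m$ an integer $w(T)$, which plays the role of the size of an exponential sum over $T$. Then we bound $w(T)$ when the tuples in $T$ are sufficiently independent (Corollary \ref{cor:indep}).

\subsection{The Gysin map}

The universal hypersurface $\cX\subset\P^N\times V$ is a smooth connected divisor. For a finite coefficient ring $\Lambda$ killed by a power of $\ell$, its cycle class generates
\[H^2_{\cX}(\P^N\times V,\Lambda)=\Hom(\Lambda_{\cX}[-2],\Lambda)\]
(see \cite[Cycle]{SGA}). Complete this morphism to a distinguished triangle and pull it back to $W\times\{F\}$. We obtain
\begin{equation}\label{eq:triangle}
\cK\longrightarrow\Lambda_{X_F}[-2]\xrightarrow{\ \gamma\ }\Lambda_W\longrightarrow\cK[1].
\end{equation}
For each locally closed $T\subset W$, the morphism $\gamma$ induces the Gysin map $H_{j+2}(T)\to H_j(X_F\cap T)$. These maps are compatible with the long exact sequence of a closed subset. If $C$ is integral and $F$ does not vanish on $C$, the Gysin map sends the class of $C$ to the class of the divisor of $F$ on $C$.

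Now let $\Lambda$ be a finite field of characteristic $\ell$. For a locally closed $T\subset W^m$, define
\[w(T)=\sup\{j\mid H^j_c(T,\cK^{\boxtimes m})\neq 0\}\in\Z\cup\{-\infty\}.\]
This depends on $F$, but not on the choice of the finite field $\Lambda$.

\begin{lemma}\label{lem:w}
\begin{itemize}
\item[a)] If $T'\subset T$ is closed, then $w(T)\leq\max(w(T'),w(T-T'))$.
\item[b)] We have $w(T\times T')=w(T)+w(T')$, and a point of $W^m$ has $w\leq 2m$.
\item[c)] For a morphism $g\colon T\to U$, we have $w(T)\leq 2\dim U+\max_{u}w(g^{-1}(u))$, where $u$ ranges over the closed points of $U$.
\item[d)] If $T\subset W$ and $w(T)\leq n+1$, then $H_{j+2}(T)\to H_j(X_F\cap T)$ is bijective for $j\geq n$ and injective for $j=n-1$, with coefficients in $\FF_\ell$, $\Z_\ell$ or $\Q_\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) is the long exact sequence. Part b) is the K\"unneth formula, together with the fact that the stalks of $\cK$ lie in degrees $1$ and $2$. Part c) is the Leray spectral sequence.

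For d), note that $R\Gamma_c(T,\cK)$ with $\Z_\ell$-coefficients is a perfect complex, whose reduction modulo $\ell$ is the same complex with $\FF_\ell$-coefficients. Hence it is represented by a complex of finite free modules in degrees $\leq n+1$. Apply $R\Gamma_c(T,-)$ to (\ref{eq:triangle}) and dualize.
\end{proof}

\subsection{A bound for $w$ in characteristic $p$}\label{sec:charp}

In this subsection, $p>0$. Enlarge $\Lambda$ so that there is a nontrivial character $\psi\colon\FF_p\to\Lambda^*$, and let $\cL_\psi$ be the Artin--Schreier sheaf. We use the following facts from \cite[\S2]{KL}: the Fourier transform, with kernel $\cL_\psi$ of the duality pairing and with a shift by $\dim V$, is an equivalence $D^b_c(V^*,\Lambda)\to D^b_c(V,\Lambda)$, and it is exact for the perverse $t$-structures.

Let $A\subset V^*$ be the set of nonzero multiples of the functionals given by evaluation at points of $W$. The projection $\pi\colon A\to W$ is the complement of the zero section in $\cO(-d)|_W$. Each $F\in V$ is a function on $A$.

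\begin{lemma}\label{lem:ident}
We have $\cK\simeq R\pi_!\cL_\psi(F)$.
\end{lemma}

\begin{proof}
It suffices to prove this for the universal form, on $\P^N\times V$. Let $\bar\pi$ be the projection of the whole line bundle. Restriction to the zero section gives a triangle
\[R\pi_!\cL_\psi(F)\longrightarrow R\bar\pi_!\cL_\psi(F)\longrightarrow\Lambda.\]
The middle term is $\Lambda_{\cX}[-2]$, because $H^*_c(\A^1,\cL_\psi(ct))=0$ for $c\neq 0$. So the second arrow is a scalar multiple of the cycle class of $\cX$. Restrict it to $\{x\}\times L$, where $L\subset V$ is a line through $0$ on which evaluation at $x$ is nonzero. Up to shift, it becomes the Fourier transform of the nonzero morphism $\Lambda_{\A^1}\to\Lambda_{\{0\}}$. Hence the scalar is nonzero.
\end{proof}

Let $\Omega\supset k$ be an algebraically closed field. We now work over $\Omega$, and take $F\in V\otimes\Omega$. For an algebraically closed field $k'$ between $k$ and $\Omega$, put
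\[c(F/k')=\dim V-\trdeg_{k'}k'(F),\]
where $k'(F)$ is generated by the coefficients of $F$. This is the codimension of the smallest closed subset defined over $k'$ that contains $F$. Clearly,
\begin{equation}\label{eq:trdeg}
c(F/k')\leq c(F/k)+\trdeg_k k'.
\end{equation}

The next lemma is the argument of Katz and Laumon.

\begin{lemma}\label{lem:KL}
Let $T\subset W^m$ be locally closed and defined over $k'$. Let $A_T\subset A^m$ be its preimage, and let $\mu\colon A_T\to V^*$ be the addition map. Then
\[w(T)\leq\dim(A_T\times_{V^*}A_T)+c(F/k').\]
\end{lemma}

\begin{proof}
Let $\delta$ be the dimension of the fiber product. The sheaf $R^j\mu_!\Lambda$ is supported where the fibers of $\mu$ have dimension at least $j/2$, and this set has dimension at most $\delta-j$. So $R\mu_!\Lambda[\delta]$ lies in ${}^pD^{\leq 0}$, and the same holds for its Fourier transform.

By Lemma \ref{lem:ident} and the K\"unneth formula, the stalk at $F$ of the $u$-th cohomology sheaf of this transform is $H_c^{u+\delta+\dim V}(T,\cK^{\boxtimes m})$. The support of this sheaf is defined over $k'$ and has dimension at most $-u$. If the stalk is nonzero, then $\trdeg_{k'}k'(F)\leq -u$, that is, $u+\delta+\dim V\leq\delta+c(F/k')$.
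\end{proof}

\begin{lemma}\label{lem:union}
A union $\Gamma$ of $\kappa$ independent sets imposes independent conditions on forms of degree $d$.
\end{lemma}

\begin{proof}
Fix $x\in\Gamma$ and a linear form $v$ with $v(x)\neq 0$. Let $B$ be one of the $\kappa$ sets. Choose a linear form $u$ that vanishes at $x$ and at no point of $B-\{x\}$. Since $B$ is independent, some form $G$ of degree $e$ satisfies $uG=v^{e+1}$ on $B-\{x\}$. Then $v^{e+1}-uG$ vanishes on $B-\{x\}$ and not at $x$. Multiplying these $\kappa$ forms together with $v^{d-\kappa(e+1)}$, we get a form of degree $d$ that vanishes on $\Gamma-\{x\}$ and not at $x$.
\end{proof}

\begin{corollary}\label{cor:indep}
Let $T\subset W^m$ be locally closed and defined over $k'$. Suppose that for every tuple in $T$, the set of its entries is a union of $3n+1$ independent sets. Then
\[w(T)\leq(n+1)m+c(F/k').\]
\end{corollary}

\begin{proof}
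A point of $A_T\times_{V^*}A_T$ is a relation $\sum a_j=\sum a_j'$ among $2m$ elements of $A$. Suppose that they lie over $s$ distinct points of $W$. By Lemma \ref{lem:union}, the relation holds separately over each of these points. This gives $s$ independent linear equations for the $2m$ scalars. The scalars are nonzero, so each point occurs at least twice, and $s\leq m$. Therefore the fiber product has dimension at most
\[\max_{s\leq m}(ns+2m-s)=(n+1)m.\]
Now apply Lemma \ref{lem:KL}.
\end{proof}

\section{The key step}

We keep the setting of Section \ref{sec:charp}: $p>0$, and all points and flats are taken over $\Omega$. The purpose of this section is to prove the following

\begin{proposition}\label{prop:key}
For every $F\in V\otimes\Omega$, there is a flat $Y$ with $\rk Y\leq c(F/k)$ such that $w(Y'-Y)\leq n+1$ for every flat $Y'\supset Y$.
\end{proposition}

\subsection{A chain of flats}

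Start with $Y_0=\emptyset$. Suppose that $Y_{a-1}$ has been chosen. If some flat $Y'\supset Y_{a-1}$ satisfies $w(Y'-Y_{a-1})\geq n+2$, let $Y_a$ be such a flat of the smallest possible rank; otherwise, stop. The ranks increase strictly, so the process stops at some flat $Y=Y_s$. Put
\[r_a=\rk Y_a-\rk Y_{a-1},\qquad r=\sum_{a=1}^s r_a=\rk Y.\]
We have to prove that $r\leq c(F/k)$, and we may assume that $s\geq 1$.

Choose points $z_1,\dots,z_r$ such that each $Y_a$ is spanned by the first $\rk Y_a$ of them. Put $\nu=3n+2$ and $m=\nu r$, and consider
\[T=\prod_{a=1}^s(Y_a-Y_{a-1})^{\nu r_a}\subset W^m.\]
We refer to the $\nu r_a$ coordinates in the $a$-th factor as the $a$-th \emph{block}. By Lemma \ref{lem:w}b,
\begin{equation}\label{eq:lower}
w(T)\geq(n+2)m.
\end{equation}

\subsection{Sorting the points}

Let $(y_1,\dots,y_m)\in T$. The $a$-th block is given $\nu$ bins $B_{a,1},\dots,B_{a,\nu}$, which start out empty. Go through the points of the block in order. Place $y_j$ in the first bin $B_{a,t}$ for which
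\[y_j\notin\langle Y_{a-1}\cup B_{a,t}\rangle,\]
and \emph{reject} $y_j$ if there is no such bin. At every stage, we have
\begin{gather*}
Y_a\supset\langle Y_{a-1}\cup B_{a,1}\rangle\supset\dots\supset\langle Y_{a-1}\cup B_{a,\nu}\rangle,\\
\rk(Y_{a-1}\cup B_{a,t})=\rk Y_{a-1}+\#B_{a,t}.
\end{gather*}
Indeed, a point enters bin $t+1$ only if it already lies in the flat of bin $t$. These formulas have three consequences.
\begin{itemize}
\item[(i)] The last bin of a block is a smallest one. In particular, $\#B_{a,\nu}\leq r_a$.
\item[(ii)] For each $t$, the set $\bigcup_a B_{a,t}$ is independent. This is because $B_{a,t}$ lies in $Y_a$ and is independent modulo $Y_{a-1}$.
\item[(iii)] A point $y_j$ of block $a$ is rejected if and only if it lies in the flat $Y^{(j)}=\langle Y_{a-1}\cup B_{a,\nu}\rangle$, where the bin is taken just before $y_j$ is sorted. At that moment, fewer than $\nu r_a$ points of the block have been sorted, so $\#B_{a,\nu}<r_a$ and $\rk Y^{(j)}<\rk Y_a$. By the choice of $Y_a$,
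\[w(Y^{(j)}-Y_{a-1})\leq n+1.\]
\end{itemize}

The \emph{type} of the tuple is the function $\sigma\colon\{1,\dots,m\}\to\{1,\dots,\nu,\infty\}$ that records the bin of each point, with $\infty$ for rejection. Let $T_\sigma\subset T$ be the set of tuples of type $\sigma$. It is given by prescribing the ranks of certain sets of the points $y_j$ and $z_u$, so it is locally closed. Moreover, on the locus where $\sigma(1),\dots,\sigma(j-1)$ are prescribed, each condition $\sigma(j)>t$ is closed. So the $T_\sigma$ arise from $T$ by repeatedly splitting into a closed subset and its complement. By Lemma \ref{lem:w}a, there is a type $\sigma$ with
\begin{equation}\label{eq:type}
w(T)\leq w(T_\sigma).
\end{equation}

\subsection{Fixing the last bins}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $P$, $Q$, $R$ be the sets of indices $j$ with $\sigma(j)=\nu$, $\sigma(j)<\nu$, $\sigma(j)=\infty$, respectively. By (i), we have $\#P\leq r$. Consider the projection $g\colon T_\sigma\to W^P$, and let $y=(y_j)_{j\in P}$ be a point of its image.

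Rejected points do not change the bins, and the flats $Y^{(j)}$ depend only on $y$. Therefore, by (iii), the fiber is a product
\[g^{-1}(y)=\{y\}\times T'\times\prod_{j\in R}\bigl(Y^{(j)}-Y_{a(j)-1}\bigr).\]
Here $a(j)$ is the block of $j$, and $T'\subset W^Q$ is the set of $(y_j)_{j\in Q}$ such that each $y_j$ lies in $Y_{a(j)}-Y_{a(j)-1}$ and the sequence $(y_j)_{j\in P\cup Q}$ is sorted as $\sigma$ prescribes.

The set $T'$ is locally closed. It is defined over the algebraic closure $k'$ of the field generated over $k$ by $y$ and $z_1,\dots,z_r$, and $\trdeg_k k'\leq n\,\#P+nr$. By (ii), the entries of each tuple in $T'$ form a union of $\nu-1=3n+1$ independent sets. So Corollary \ref{cor:indep} and (\ref{eq:trdeg}) give
\[w(T')\leq(n+1)\,\#Q+c(F/k)+n\,\#P+nr.\]
Each rejected factor has $w\leq n+1$, and $w(\{y\})\leq 2\,\#P$. By parts b) and c) of Lemma \ref{lem:w},
\begin{align*}
w(T_\sigma)&\leq(2n+2)\,\#P+(n+1)(m-\#P)+c(F/k)+n\,\#P+nr\\
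&=(n+1)m+c(F/k)+(2n+1)\,\#P+nr\\
&\leq(n+1)m+c(F/k)+(3n+1)r.
\end{align*}
Comparing with (\ref{eq:lower}) and (\ref{eq:type}), we find that
\[(3n+2)r=m\leq c(F/k)+(3n+1)r.\]
Hence $r\leq c(F/k)$.
\end{proof}

\section{Subvarieties of small degree}

Theorem \ref{thm:lef} will produce subvarieties of degree at most $e$ on which $F$ is special. Here we count the conditions that this imposes on $F$, following the pattern of the small degree case in \cite{S}. The characteristic is again arbitrary. Let $W$ be projective, let $1\leq b\leq n-1$, and put $\beta=\binom{d+b}{b}$.

\subsection{Hilbert functions}

Let $C\subset\P^N$ be a closed subvariety of pure dimension $b$ and degree $\delta$. Then for all $u\geq 0$,
\begin{equation}\label{eq:hilb}
\sum_{t=0}^{\min(\delta-1,u)}\binom{u-t+b}{b}\leq h_C(u)\leq\delta\binom{u+b}{b}.
\end{equation}
The upper bound is Chardin's theorem \cite{Ch}. For the lower bound, a general linear projection maps $C$ onto a reduced hypersurface of degree $\delta$ in $\P^{b+1}$, and the left side is the Hilbert function of that hypersurface.

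\begin{lemma}\label{lem:smallflat}
A flat $Y$ with $\rk Y<\binom{e+b+1}{b+1}$ has dimension at most $b$, and its $b$-dimensional components have total degree at most $e$.
\end{lemma}

\begin{proof}
A subvariety of dimension $b+1$ has a finite linear projection onto $\P^{b+1}$, so its rank is at least $\binom{e+b+1}{b+1}$. For $u=e$ and $\delta\geq e+1$, the left side of (\ref{eq:hilb}) equals $\binom{e+b+1}{b+1}$.
\end{proof}

We will also need two estimates, which follow by writing the ratios to $\beta$ as products of $b$ factors and using $\kappa(e+1)\leq d$:
\begin{equation}\label{eq:binom}
\binom{e+b}{b}\leq\frac{\beta}{\kappa},\qquad\binom{d-e+b}{b}\geq\Bigl(1-\frac{b}{\kappa}\Bigr)\beta.
\end{equation}

\subsection{The number of conditions}

Say that $F$ is \emph{degenerate along} $C$ if each irreducible component of $C$ either lies in $V(F)$, or meets $V(F)$ only in singular points of $C$. For $1\leq\delta\leq e$, let $G_\delta\subset V$ be the closure of the set of forms that are degenerate along some closed subvariety $C\subset W$ of pure dimension $b$ and degree $\delta$.

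\begin{lemma}\label{lem:cond}
We have $\codim G_\delta\geq\frac23\,\delta\beta$.
\end{lemma}

\begin{proof}
As a set, $C$ is the intersection of the cones obtained from its general projections to $\P^{b+1}$. These have degree $\delta\leq e$, so $C$ is a flat. By (\ref{eq:hilb}), it is spanned by $\delta\binom{e+b}{b}$ of its points. So the varieties $C$ are parametrized by a constructible set of dimension at most $n\delta\binom{e+b}{b}$.

Fix $C$ and a component $C'$, and let $F$ be degenerate along $C$. If $F|_{C'}\neq 0$, then its divisor on the normalization of $C'$ is effective, has a fixed degree, and is supported in a fixed proper closed subset. There are only finitely many such divisors, and each determines $F|_{C'}$ up to a scalar. Since $C$ has at most $\delta$ components, the possible restrictions $F|_C$ form a set of dimension at most $\delta$. So the forms degenerate along $C$ have codimension at least $h_C(d)-\delta$.

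By (\ref{eq:hilb}) and (\ref{eq:binom}), we conclude that
\[\codim G_\delta\geq\delta\binom{d-e+b}{b}-(n+1)\delta\binom{e+b}{b}\geq\Bigl(1-\frac{2n}{\kappa}\Bigr)\delta\beta\geq\frac23\,\delta\beta.\qedhere\]
\end{proof}

\section{Proof of the main theorems}

We first derive Theorem \ref{thm:lef} from Proposition \ref{prop:key}, passing to characteristic $0$ by spreading out. The other two theorems then follow with the help of Lemma \ref{lem:cond}.

\subsection{The Lefschetz theorem}

\begin{proof}[Proof of Theorem \ref{thm:lef}]
Let $\mathcal E_h$ be the set of $F$ for which there is no flat $Y$ of rank at most $h$ with $w(Y'-Y)\leq n+1$ for all flats $Y'\supset Y$. By Lemma \ref{lem:w}d, it suffices to prove that its closure $E_h$ has codimension greater than $h$.

We claim that $\mathcal E_h$ is constructible, compatibly with extension of the algebraically closed base field. Write $Y=\langle y\rangle$ and $Y'=\langle y\cup y'\rangle$, for tuples $y$ and $y'$ of points of bounded length. After we stratify the space of pairs $(y,y')$ by the ranks of $Y$ and $Y'$, the varieties $Y'-Y$ form algebraic families. By the constructibility and base change theorems for direct images with compact support, the condition $w(Y'-Y)\leq n+1$ is constructible in $(F,y,y')$. The claim now follows from Chevalley's theorem.

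Suppose that $p>0$. Let $F\in V\otimes\Omega$ be a geometric generic point of a component of $E_h$. Then $F$ belongs to $\mathcal E_h$, so $c(F/k)>h$ by Proposition \ref{prop:key}. This means that the component has codimension greater than $h$.

Suppose that $p=0$. Spread $W$ out to a locally closed subscheme of $\P^N_R$ with $n$-dimensional fibers, where $R\subset k$ is a finitely generated $\Z[1/\ell]$-algebra. The triangle (\ref{eq:triangle}) comes from one over $R$. So the argument above gives a constructible subset of the space of forms over $R$, whose geometric fibers are the corresponding sets $\mathcal E_h$. Over every closed point of $\operatorname{Spec}R$, the codimension is greater than $h$. The fiber dimension is a constructible function on $\operatorname{Spec}R$, so the same bound holds over the generic point.
\end{proof}

\subsection{The homology in degrees at least $2b$}

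\begin{proof}[Proof of Theorem \ref{thm:cycles}]
Put
\[M=\frac12\binom{e+b+1}{b+1}=\frac{e+b+1}{2(b+1)}\binom{e+b}{b},\qquad\e=\frac{d}{14n^2}.\]
We have
\begin{equation}\label{eq:eps}
\e\leq e,\qquad\e\binom{e+b}{b}\leq M\leq\frac23\,\e\beta.
\end{equation}
Indeed, since $n\geq 2$, we have $\e\leq\frac{d}{2n\kappa}\leq\frac{e+b+1}{2(b+1)}\leq e$, which gives the first two inequalities. For the third, (\ref{eq:binom}) gives $M\leq\frac{(e+1)\beta}{2\kappa}\leq\frac{d\beta}{2\kappa^2}$.

Let $h$ be the largest integer less than $M$, and define
\[E=E_h\cup\bigcup_{\e<\delta\leq e}G_\delta.\]
By Theorem \ref{thm:lef}, Lemma \ref{lem:cond} and (\ref{eq:eps}), we have $\codim E\geq M$. Let $F\notin E$, write $X=X_F$, and let $Y$ be the flat given by Theorem \ref{thm:lef}. By Lemma \ref{lem:smallflat}, we have $\dim Y\leq b$.

Let $j\geq 2b$. Then $H_{j+2}(W)\to H_{j+2}(W-Y)$ is bijective, because $H_{j+2}(Y)=H_{j+1}(Y)=0$. Since $j\geq n$, it follows that the composition
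\[H_{j+2}(W)\longrightarrow H_j(X)\longrightarrow H_j(X-Y)\]
is bijective. So the long exact sequence of $X\cap Y\subset X$ splits in these degrees, and
\[H_j(X)=H_{j+2}(W)\oplus H_j(X\cap Y).\]
The last summand vanishes for $j>2b$. For $j=2b$, it is free on the $b$-dimensional components of $X\cap Y$. These are components of $Y$, so they have degree at most $e$, and hence at most $\e$ by the choice of $E$.

It remains to show that every integral $b$-dimensional $C\subset X$ of degree at most $\e$ lies in $Y$. Let $Y'=\langle Y\cup C\rangle$. By (\ref{eq:hilb}) and (\ref{eq:eps}), we have $\rk Y'<2M$, so $\dim Y'\leq b$ and $H_{2b+2}(Y'-Y)=0$. The last assertion of Theorem \ref{thm:lef} gives $H_{2b}(X\cap(Y'-Y))=0$. Thus $X\cap(Y'-Y)$ has no $b$-dimensional component, and $C\subset Y$.
\end{proof}

\subsection{The largest component}

Now let $W=\P^n$ and $b=\lceil i/2\rceil$, and suppose that $d\geq\kappa^{b+2}$. We keep the notation of the previous proof. Note that $G_1=Z^1$.

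We claim that
\begin{equation}\label{eq:M}
M\geq 2\beta.
\end{equation}
Indeed, $\kappa(e+1+t)\geq d+t$ for $t\geq 1$, and $e+1\geq\kappa^{b+1}\geq 4(b+1)\kappa^b$. Therefore
\[\prod_{t=1}^{b+1}(e+t)\geq 4(b+1)\prod_{t=1}^b(d+t),\]
which is (\ref{eq:M}).

\begin{lemma}\label{lem:contain}
We have $D^i\subset E\cup G_1\cup\dots\cup G_e$.
\end{lemma}

\begin{proof}
Let $F$ lie outside the closed set on the right, and take $X$ and $Y$ as above. We show that $H_{j+2}(\P^n,\Q_\ell)\to H_j(X,\Q_\ell)$ is bijective for $j\geq i$. Since $F$ vanishes on no $b$-dimensional component of $Y$, we have $\dim(X\cap Y)\leq b-1$. So Theorem \ref{thm:cycles} settles the degrees $j\geq 2b$.

The remaining case is $j=i=2b-1$. The Gysin maps give a morphism between the exact sequences
\[\begin{array}{ccccccc}
0&\to&H_{2b+1}(\P^n)&\to&H_{2b+1}(\P^n-Y)&\to&H_{2b}(Y),\\
0&\to&H_{2b-1}(X)&\to&H_{2b-1}(X-Y)&\to&H_{2b-2}(X\cap Y).
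\end{array}\]
The middle map is bijective because $2b-1\geq n$. So it suffices to show that the map on the right is injective. It sends a $b$-dimensional component $C_a$ of $Y$ to the nonzero effective cycle $X\cdot C_a$, and its target has the $(b-1)$-dimensional components of $X\cap Y$ as a basis.

Suppose that there is a nontrivial relation $\sum\lambda_a\,X\cdot C_a=0$. Let $C$ be the union of the $C_a$ with $\lambda_a\neq 0$. For each of them, every component of $X\cap C_a$ must lie on a second component of $C$. Thus $F$ is degenerate along $C$. But $\deg C\leq e$, so this contradicts the choice of $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
The pairs $(L,F)$, where $L$ is a $b$-plane and $F|_L=0$, form a vector bundle over the Grassmannian, of total dimension $\dim V-a_{n,b}(d)$. Its image $Z^1$ is closed and irreducible, and $\codim Z^1\leq\beta<M$. So a general $F\in Z^1$ lies outside $E$. By Theorem \ref{thm:cycles}, the hypersurface $V(F)$ contains only finitely many $b$-planes, and $\dim H_{2b}(V(F),\Q_\ell)\geq 2$. Hence $\codim Z^1=a_{n,b}(d)$ and $Z^1\subset D^i$.

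By Lemmas \ref{lem:contain} and \ref{lem:cond} and by (\ref{eq:M}), every component of $D^i$ other than $Z^1$ has codimension at least $\frac43\beta>a_{n,b}(d)$. This proves the first assertion.

Now let $i=2b$. An integral $b$-dimensional variety of degree $2$ is a quadric in a $(b+1)$-plane. These quadrics form an irreducible family with constant Hilbert function. So $Z^2$ is irreducible, and
\[\tfrac43\beta\leq\codim Z^2\leq\beta+\binom{d+b-1}{b}<2\beta,\]
where the lower bound holds because $Z^2\subset G_2$. As before, Theorem \ref{thm:cycles} shows that $Z^2\subset D^i$. It also shows that
\[D^i\subset Z^1\cup Z^2\cup E\cup G_3\cup\dots\cup G_e,\]
and all the sets after $Z^2$ have codimension at least $2\beta$. Finally, $Z^2\not\subset Z^1$. Otherwise a general member of $Z^2$ would vanish on the union of a quadric and a plane, and we would have $Z^2\subset G_3$, which the codimensions rule out.
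\end{proof}

\section{Applications}

Throughout this section, $W=\P^n$.

\subsection{Factorial hypersurfaces}

\begin{proof}[Proof of Corollary \ref{cor:fact}]
Take $b=n-2$, so that $2b\geq n$. Recall that $F$ is factorial if and only if $X=V(F)$ is normal and $\Cl X$ is generated by the hyperplane class $H$. No member of $Z^1$ is factorial, because a plane has degree $1$, which is not a multiple of $d$. We will exhibit two sets of codimension at least $\beta>a_{n,b}(d)$ such that every $F$ outside them and outside $Z^1$ is factorial.

The first is the set of $F$ with $\dim V(F)_{\rm sing}\geq b$. Let $Z$ be one of its components, and consider the pairs $(F,x)$ with $F\in Z$ and $x$ a singular point of $V(F)$. By generic smoothness, at a general point of a component dominating $Z$, each $G\in T_FZ$ lifts to a tangent vector. Differentiating the identity $F(x)=0$ along it gives $G(x)=0$. So for general $F$, the space $T_FZ$ vanishes on a variety of dimension at least $b$, and $\codim Z\geq\beta$.

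The second is the set of $F\notin Z^1$ for which the Gysin map $H_{j+2}(\P^n,\Z)\to H_j(X,\Z)$ on singular homology fails to be bijective for some $j\geq 2b$. These maps come from a morphism of constructible complexes on $V$. So this set is a finite union of irreducible locally closed strata, along each of which they are locally constant. On a given stratum, bijectivity fails after tensoring with $\Z_\ell$ for some prime $\ell$. By Theorem \ref{thm:cycles} for this prime, the stratum lies in $E\cup G_2\cup\dots\cup G_e$. So its codimension is at least $\frac43\beta$.

Let $F$ lie outside both sets and outside $Z^1$. Then $X$ is normal, and its smooth locus $U$ has complement of dimension at most $n-3$. Poincar\'e duality on $U$ gives
\[H^1(U,\Z)=H_{2n-3}(X,\Z)=0,\qquad H^2(U,\Z)=H_{2n-4}(X,\Z)=\Z\cdot c_1(H).\]
By the first equality, a smooth compactification of $U$ has first Betti number $0$. So $\Cl X=\Pic U$ is finitely generated. By the Kummer sequence, an element of the kernel of $c_1\colon\Pic U\to H^2(U,\Z)$ is divisible by every positive integer in $\Pic U$, and hence is zero. Therefore $\Cl X=\Z H$.
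\end{proof}

\subsection{Tjurina numbers and density over a finite field}

The total Tjurina number $\tau$ of $V(F)$ is the length of the singular scheme $V(F,\partial F/\partial x_0,\dots,\partial F/\partial x_n)$. Let $J$ be the ideal sheaf of this scheme, and let $\Sigma$ be its support.

\begin{proof}[Proof of Corollary \ref{cor:dens}a]
Let $L\subset V$ be the space of sections of $J^3(d)$. Since $J$ is locally generated by $n+1$ elements,
\[\codim L\leq\Bigl(1+(n+1)+\binom{n+2}{2}\Bigr)\tau=\binom{n+3}{2}\tau.\]
By Theorem \ref{thm:defect}, it suffices to show that $F+L\subset D^n$.

Consider the family $\mathcal Y\to L$ with fiber $V(F+G)$ over $G$. We claim that along $\Sigma\times L$, it is \'etale locally isomorphic over $L$ to $V(F)\times L$. This is Tougeron's argument, which works in any characteristic. Take a point of $\Sigma$ as the origin of an affine chart. Let $f$ be the equation of $V(F)$ there, and let $f_1,\dots,f_n$ be its partial derivatives. Up to a unit, the equation of $\mathcal Y$ near $\{0\}\times L$ is $f+\sum c_{ij}f_if_j$, where the $c_{ij}$ vanish on $\{0\}\times L$. Write
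\[f(x+\xi)=f(x)+\sum_i f_i\xi_i+\sum_{u,v}Q_{uv}(x,\xi)\,\xi_u\xi_v,\]
and substitute $\xi_i=\sum_j y_{ij}f_j$, with new variables $y_{ij}$. The equations
\[y_{ij}+\sum_{u,v}Q_{uv}(x,\xi)\,y_{ui}y_{vj}=c_{ij}\]
define a scheme that is \'etale over $\A^n\times L$ along $\{x=0,\ y=0\}$. Its map $(x+\xi,G)$ to $\A^n\times L$ is also \'etale there, because $\xi$ vanishes to second order. This map pulls $f$ back to the equation of $\mathcal Y$, which proves the claim.

In particular, $\Sigma\times L$ is open in the singular locus of $\mathcal Y\to L$. Remove from $L$ the image of the rest of this locus, which is closed and does not contain $0$. Over the remaining open set, the proper morphism $\mathcal Y\to L$ is \'etale locally either smooth or a product. So it is locally acyclic \cite[Th.~finitude]{SGA}, and the Betti numbers of its fibers are constant. Hence $F+G$ has defect for general $G\in L$.
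\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dens}b]
By part a), it suffices to show that the upper density of the forms with $\tau>t$ tends to $0$ as $t\to\infty$; here $\tau=\infty$ is allowed. By \cite[Lemmas 2.4 and 2.6]{P}, the upper density of the forms that are singular at some closed point of degree at least $r$ tends to $0$ as $r\to\infty$. So it is enough to treat the local Tjurina number at a single closed point.

The condition that this number exceeds $t$ depends only on a finite jet of $F$, and for large $d$ these jets are equidistributed. It remains to see that if $k_0$ is a finite field and $f\in k_0[[x_1,\dots,x_n]]$ is random for the Haar measure, then $(f_1,\dots,f_n)$ has finite colength almost surely.

We use Poonen's decomposition \cite{P}. Write $f=g_0+\sum g_i^px_i$, with independent random $g_0,\dots,g_n$. Then $f_i=\partial g_0/\partial x_i+g_i^p$. Fix $g_0,\dots,g_{i-1}$, and let $\mathfrak p$ be one of the finitely many minimal primes of $(f_1,\dots,f_{i-1})$ that have positive dimension. The set of $g_i$ with $f_i\in\mathfrak p$ is empty or a coset of $\mathfrak p$. It has measure zero, since $\mathfrak p$ has infinite index. By induction on $i$, the quotient by $(f_1,\dots,f_i)$ almost surely has dimension at most $n-i$.
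\end{proof}

\end{document}
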